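\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\mathrm{div}_\mu}
\newcommand{\II}{\mathrm{II}}

\title[Sharp comparison of variational eigenvalues]{Sharp comparison of variational eigenvalues\\ of the $p$-Laplacian under a Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lambda_{k,p}$ be the $k$-th variational eigenvalue of the $p$-Laplacian on a convex set, or on a closed manifold with nonnegative Ricci curvature. We prove that $\lambda_{k,p}^{1/p}/\pi_p$ is nonincreasing in $p$, for every $k$. The limit $p\searrow1$ gives the higher order Buser inequality $\lambda_{k,2}\le\pi^2h_k^2/4$, where $h_k$ is the $k$-way Cheeger constant. The limit $p\nearrow\infty$ extends the Payne--Weinberger and Zhong--Yang estimates to the whole spectrum. The constants are optimal for every index and in every dimension.
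\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $M$ be a smooth, compact and connected Riemannian manifold of dimension $N$, possibly with boundary. We equip it with a probability measure $\mu=e^{-W}\,\mathrm{vol}$, where $W$ is smooth, and we write $\dv X=\mathrm{div}X-\langle\nabla W,X\rangle$. Integrals and norms refer to $\mu$. We always assume that
\begin{equation}\label{ricci}
\Ric_\mu:=\Ric+\nabla^2W\ge-K,\qquad\mbox{for some }K\ge0.
\end{equation}
Let $n$ be the outer unit normal to $\partial M$ and let $\II(X,X)=\langle\nabla_Xn,X\rangle$. We treat two situations at once:
\begin{itemize}
\item[(N)] $\partial M$ is empty or $\II\ge0$, and we set $X_p=W^{1,p}(M)$;
\item[(D)] $\partial M\neq\emptyset$ and $\mathrm{tr}\,\II-\langle\nabla W,n\rangle\ge0$, and we set $X_p=W^{1,p}_0(M)$.
\end{itemize}
For $1<p<\infty$, an eigenfunction with eigenvalue $\lambda$ is a function $u\in X_p\setminus\{0\}$ such that
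\begin{equation}\label{eq}
\int|\nabla u|^{p-2}\langle\nabla u,\nabla\varphi\rangle\,d\mu=\lambda\int|u|^{p-2}u\,\varphi\,d\mu,\qquad\mbox{for every }\varphi\in X_p.
\end{equation}
The {\it variational eigenvalues} are $\lambda_{k,p}=\Lambda_k(p)^p$, where
\begin{equation}\label{minmax}
\Lambda_k(p):=\inf_{\gamma(\mathcal A)\ge k}\ \max_{u\in\mathcal A}R_p(u),\qquad R_p(u):=\frac{\|\nabla u\|_p}{\|u\|_p}.
\end{equation}
Here $\mathcal A$ ranges over the compact symmetric subsets of $X_p\setminus\{0\}$. The {\it genus} $\gamma(\mathcal A)$ is the least $j$ for which there is an odd continuous map from $\mathcal A$ to $\mathbb R^j\setminus\{0\}$. For $p=2$ these are the usual eigenvalues, repeated according to multiplicity, see \cite[Theorem A.2]{BPS}. For $p\ne2$ there may be other eigenvalues \cite{Bo}. With our numbering, $\Lambda_1(p)=0$ in case (N), and all the other values are positive.

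In one dimension, the exponent enters only through the factor
\[
\pi_p:=\frac{2\pi\,(p-1)^{1/p}}{p\,\sin(\pi/p)},\qquad\pi_2=\pi,\qquad\lim_{p\searrow1}\pi_p=\lim_{p\nearrow\infty}\pi_p=2.
\]
In higher dimension, the two ends of the range of $p$ lead to different geometric problems. As $p\searrow1$ one meets the {\it $k$-way Cheeger constant}
\[
h_k:=\inf\left\{\max_{1\le i\le k}\frac{\mathrm{Per}(A_i)}{\mu(A_i)}\,:\,A_1,\dots,A_k\mbox{ disjoint Borel sets of positive measure}\right\}.
\]
As usual, $\mathrm{Per}(A)$ is the infimum of $\liminf_j\|\nabla f_j\|_1$ over the Lipschitz functions $f_j\to1_A$ in $L^1$. In case (D) the $f_j$ must vanish on $\partial M$. As $p\nearrow\infty$ one meets a covering problem. In case (N), for $k\ge2$ we set
\[
D_k:=\inf\big\{D\,:\,M\mbox{ is covered by }k-1\mbox{ sets of diameter at most }D\big\},
\]
so that $D_2$ is the diameter. In case (D), for $k\ge1$ we only ask that the $k-1$ sets cover $\{\mathrm{dist}(\cdot,\partial M)>D/2\}$, so that $D_1$ is twice the inradius.

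When $K=0$, one expects to bound $\Lambda_k(p)$ from above by $h_k$, or by $\Lambda_k(q)$ with $q<p$, and from below by $1/D_k$. This paper determines the best constants in all these inequalities.

\begin{remark}[The first nontrivial eigenvalue]
Let $K=0$. In case (N), the bound $\lambda_{2,2}\le C\,h_2^2$ is Buser's inequality \cite{Bu}. Ledoux \cite{Le} made the constant independent of $N$, and De Ponti and Mondino \cite{DPM} obtained $C=\pi$. E.~Milman \cite{Mi} proved that the numbers $\Lambda_2(p)$ are comparable with each other, independently of $N$. The sharp bound $\Lambda_2(p)\ge\pi_p/D_2$ is due to Payne and Weinberger \cite{PW} and Zhong and Yang \cite{ZY} for $p=2$; see \cite{FNT,Va} for general $p$.

In case (D), on convex sets, the corresponding results are the inradius estimate of Hersch \cite{He} and the reverse Cheeger inequality of Parini \cite{Pa} and Brasco \cite{Br}. The problem of maximizing $\Lambda_1(p)/\Lambda_1(q)$ among convex sets, for arbitrary $q<p$, was raised by Briani, Buttazzo and Prinari \cite{BBP}.
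\end{remark}

\begin{remark}[Higher eigenvalues]
For closed manifolds with $K=0$, Funano \cite{Fu} proved that $\Lambda_k(2)\le C\,k^3\,h_k$ and asked for the correct dependence on $k$. Liu \cite{Liu} improved the factor to $C\,k$. Lower bounds for $\Lambda_k(2)$ in terms of coverings, with constants depending on $N$, go back to Gromov \cite[Appendix C]{Gr}. The sharp arguments quoted in the previous remark use only one or two nodal domains of an eigenfunction, and they do not detect its index.
\end{remark}

\subsection{Main result}
We show that the one-dimensional dependence on $p$ is extremal, for every index.

\begin{theorem}\label{main}
Assume \eqref{ricci} and either {\rm(N)} or {\rm(D)}. There is a universal constant $C_0$ such that, for every $k\ge1$, the function
\[
p\longmapsto\left(\frac{\Lambda_k(p)}{\pi_p}\right)^2+\frac{C_0\,K}{p}
\]
is nonincreasing on $(1,\infty)$. In particular, if $K=0$ then
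\begin{equation}\label{mono}
\frac{\Lambda_k(p)}{\pi_p}\le\frac{\Lambda_k(q)}{\pi_q},\qquad\mbox{for }1<q<p<\infty.
\end{equation}
\end{theorem}

\begin{corollary}[Higher order Buser and Zhong--Yang inequalities]\label{cor:ends}
Under the same assumptions, let $1<p<\infty$, and let $k\ge2$ in case {\rm(N)}, $k\ge1$ in case {\rm(D)}. Then
\begin{equation}\label{ends}
\frac1{D_k^2}-\frac{C_0\,K}{p}\le\left(\frac{\Lambda_k(p)}{\pi_p}\right)^2\le\frac{h_k^2}{4}+C_0\,K\left(1-\frac1p\right).
\end{equation}
In particular, if $K=0$ the eigenvalues of the Laplacian satisfy
\begin{equation}\label{linear}
\frac{\pi^2}{D_k^2}\le\lambda_{k,2}\le\frac{\pi^2}{4}\,h_k^2.
\end{equation}
\end{corollary}

\begin{corollary}[Convex sets]\label{cor:convex}
Inequalities \eqref{mono}, \eqref{linear} and \eqref{ends} with $K=0$ hold on every bounded open convex subset of $\mathbb R^N$, with Lebesgue measure and with Dirichlet or Neumann conditions.
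\end{corollary}

\begin{remark}[Optimality]
For every $N$, $k$, $p$ and $q$, the constants in Corollary \ref{cor:convex} cannot be improved, see Appendix \ref{app}. Thus the best constant in Funano's question does not grow with $k$. Moreover, the supremum in the problem of \cite{BBP} is $\pi_p/\pi_q$, and the same holds for every higher eigenvalue. We do not claim that the terms containing $K$ are optimal.
\end{remark}

\begin{remark}[The opposite inequality]
For $q<p$, the map $u\mapsto|u|^{p/q-1}u$ is odd and continuous from $X_p$ to $X_q$. By H\"older's inequality it gives $q\,\Lambda_k(q)\le p\,\Lambda_k(p)$, as observed by Lindqvist \cite{Lin} for $k=1$. Together with \eqref{mono}, this extends Milman's dimension-free comparison of the numbers $\Lambda_2(p)$ to every index, with constants independent of $k$.
\end{remark}

The proof has two ingredients. First, the right derivative of $\Lambda_k(p)$ is at most $\partial_pR_p(u)$, for some eigenfunction $u$. This removes the index from the problem. Second, we estimate $\partial_pR_p(u)$ for {\it every} eigenfunction, by means of a comparison result of independent interest (Theorem \ref{thm:arcsine}). For $p=2$ and $K=0$, it says that
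\[
\frac{|\nabla u|^2}{|\nabla u|^2+\lambda\,u^2},\qquad\mbox{sampled with the weight }|\nabla u|^2+\lambda\,u^2,
\]
is dominated in the convex order by the arcsine law.

\begin{remark}
The weight above is the classical $P$-function of Payne and Philippin \cite{PP}, which also underlies the gradient estimates of \cite{ZY,Va}. We use it in an integral identity, rather than through the maximum principle. Differentiating a min-max value in a parameter is in the spirit of Struwe's monotonicity trick \cite{St}. The regularization by inverse iteration is standard, see \cite{HL}. Lemma \ref{lm:lsc} below follows the $\Gamma$-convergence approach to variational eigenvalues of \cite{CDP,DM}, see also \cite{BPS}.
\end{remark}

\subsection{Plan of the paper}
Section \ref{sec:prelim} contains the facts we need on regularity, min-max values and Bochner's formula. In Section \ref{sec:arcsine} we compare eigenfunctions with the one-dimensional model. Theorem \ref{main} and its corollaries are proved in Section \ref{sec:proof}. Appendix \ref{app} discusses optimality and strict monotonicity.

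\section{Preliminaries}\label{sec:prelim}

\subsection{Regularity and inverse iteration}
We write $\Delta_pv=\dv(|\nabla v|^{p-2}\nabla v)$. Let $v\in X_p$ be a weak solution of
\[
-\Delta_pv+|v|^{p-2}v=F,
\]
with test functions in $X_p$. We use two classical estimates, whose constants may depend on $M$, $\mu$ and $p$.
\begin{itemize}
\item[(R1)] If $F\in L^s$ with $s>\max\{1,N/p\}$, then $\|v\|_\infty$ is bounded in terms of $s$ and $\|F\|_s$, see \cite{LU}.
\item[(R2)] If $v$ and $F$ are bounded, then $\|v\|_{C^{1,\alpha}(M)}$ is bounded in terms of $\|v\|_\infty$ and $\|F\|_\infty$, for some $\alpha>0$. See \cite{To}, and \cite[Theorems 1 and 2]{Lie} for the two boundary conditions.
\end{itemize}
For $c\ge0$, we consider the sublevel set
\[
S_p(c):=\{u\in X_p\,:\,\|u\|_p=1,\ \|\nabla u\|_p\le c\}.
\]
It is compact in $L^p$. We give it the $L^p$ topology, which therefore agrees with the $L^1$ topology.

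Given $u$ with $\|u\|_p=1$, let $v\in X_p$ be the unique solution of
\begin{equation}\label{resolvent}
-\Delta_pv+|v|^{p-2}v=|u|^{p-2}u,\qquad\mbox{and set}\qquad Tu:=\frac{v}{\|v\|_p}.
\end{equation}
The map $T$ is odd. By uniform convexity of $X_p$, it is continuous from the unit sphere of $L^p$ to $X_p$.

\begin{lemma}[Inverse iteration]\label{lm:T}
For $u\in S_p(c)$ we have $R_p(Tu)\le R_p(u)$. Equality holds if and only if $u$ is an eigenfunction, and then $Tu=u$. Moreover, there is $m\ge1$ such that $T^m(S_p(c))$ is a compact subset of $C^1(M)$.
\end{lemma}

\begin{proof}
Let $\|v\|=(\|\nabla v\|_p^p+\|v\|_p^p)^{1/p}$. We test \eqref{resolvent} with $v$ and with $u$. H\"older's inequality gives
\begin{equation}\label{tests}
\|v\|^p=\int|u|^{p-2}u\,v\,d\mu\le\|v\|_p\qquad\mbox{and}\qquad1\le\|v\|^{p-1}\,\|u\|.
\end{equation}
Hence $\|Tu\|\le\|v\|^{1-p}\le\|u\|$, which is the first claim. In case of equality, the first inequality in \eqref{tests} is an equality, so $v$ is a positive multiple of $u$. Then $u$ is an eigenfunction and $Tu=u$. The converse follows from uniqueness in \eqref{resolvent}.

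By \eqref{tests}, $\|v\|_p$ is bounded away from zero as $u$ varies in $S_p(c)$. Fix $\ell>1$ such that $W^{1,p}\subset L^{\ell p}$, and suppose that $u\in L^r$ with $r\ge p$. Testing \eqref{resolvent} with $|v_j|^{r-p}v_j$, where $v_j$ is $v$ truncated at the levels $\pm j$, we get
\[
(r-p+1)\int|v_j|^{r-p}|\nabla v_j|^p\,d\mu+\|v_j\|_r^r\le\|u\|_r^{p-1}\,\|v_j\|_r^{r-p+1}.
\]
Thus $\|v_j\|_r\le\|u\|_r$, and the Sobolev inequality for $|v_j|^{r/p}$ yields $\|v\|_{\ell r}\le C_r\|u\|_r$. After finitely many iterations we can apply (R1), and then (R2). So $T^m(S_p(c))$ is bounded in $C^{1,\alpha}(M)$ for some $m$. Since it is compact in $L^p$, it is compact in $C^1(M)$.
\end{proof}

In particular, every eigenfunction $u$ belongs to $C^{1,\alpha}(M)$. On the relatively open set
\[
U:=\{x\in M\,:\,\nabla u(x)\ne0\},
\]
the equation is locally uniformly elliptic and its right-hand side is H\"older continuous. By Schauder theory, $u\in C^2(U)$, up to $U\cap\partial M$. We will need no information on the critical set $M\setminus U$.

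\subsection{Lower semicontinuity of the min-max values}
We recall three properties of the genus, see \cite[Chapter II]{St}.
\begin{itemize}
\item[(G1)] It does not decrease under odd continuous maps which avoid the origin.
\item[(G2)] A compact symmetric subset of a Banach space, not containing $0$, has a symmetric neighborhood with the same genus.
\item[(G3)] If $\gamma(\mathcal A)\ge k$, every odd continuous map $\mathcal A\to\mathbb R^{k-1}$ has a zero.
\end{itemize}

\begin{lemma}\label{lm:lsc}
The function $\Lambda_k$ is lower semicontinuous on $(1,\infty)$, and $\gamma\big(S_p(\Lambda_k(p))\big)\ge k$ for every $p$.
\end{lemma}

\begin{proof}
Let $p_j\to p$ and $\Lambda_k(p_j)\to c<\infty$. We choose admissible sets $\mathcal A_j\subset X_{p_j}$, lying on the unit sphere of $L^{p_j}$, on which $R_{p_j}\le c+o(1)$.

Any sequence $u_j\in\mathcal A_j$ is eventually bounded in $W^{1,r}$, for each $r<p$. By Rellich's theorem, a subsequence converges to some $u$ in $L^s$, for some $s>p$. Then $\|u\|_p=1$. Moreover $\|\nabla u\|_r\le c$ for all $r<p$, and thus for $r=p$. In case (D), $u$ has zero trace. Hence $u\in S_p(c)$.

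It follows that every $L^1$-neighborhood of $S_p(c)$ contains $\mathcal A_j$ for large $j$. By (G1) and (G2), we have $\gamma(S_p(c))\ge k$. The choice $p_j=p$ gives the second claim. In general, $T(S_p(c))$ is admissible in \eqref{minmax}, and Lemma \ref{lm:T} gives $\Lambda_k(p)\le c$.
\end{proof}

\subsection{A Bochner inequality for level sets}
Let $u$ be an eigenfunction. On $U$ we set
\[
w:=|\nabla u|,\qquad\nu:=\frac{\nabla u}{w},\qquad H:=\dv\nu,
\]
and we denote by $\Pi$ the orthogonal projection onto $\nu^\perp$.

\begin{lemma}\label{lm:bochner}
Let $\delta>0$ and let $Z=Z(u,w)$ be a nonnegative $C^1$ function which vanishes for $w\le\delta$. Then
\begin{equation}\label{bochner}
\int_UH\,\dv(Z\,\nu)\,d\mu\ge\mathcal B(Z):=\int_U\left[Z\,\frac{|\Pi\,\nabla^2u\,\Pi|^2}{w^2}+\frac{\partial Z}{\partial w}\,\frac{|\Pi\,\nabla w|^2}{w}+Z\,\Ric_\mu(\nu,\nu)\right]d\mu.
\end{equation}
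\end{lemma}

\begin{proof}
For a smooth vector field $X$, the Ricci identity reads
\[
\dv(\nabla_XX)=\mathrm{tr}\big((\nabla X)^2\big)+X(\dv X)+\Ric_\mu(X,X).
\]
We apply the divergence theorem to $Z\,(X\,\dv X-\nabla_XX)$ and obtain
\[
\begin{split}
\int\dv X\;\dv(ZX)\,d\mu&=\int\Big[Z\,\mathrm{tr}\big((\nabla X)^2\big)+\langle\nabla_XX,\nabla Z\rangle+Z\,\Ric_\mu(X,X)\Big]d\mu\\
&\quad+\int_{\partial M}Z\,\Big[\langle X,n\rangle\,\dv X-\langle\nabla_XX,n\rangle\Big]e^{-W}\,d\mathcal H^{N-1}.
\end{split}
\]
Only first derivatives of $X$ appear here, and $Z$ has compact support in $U$. By approximation, we may therefore take $X=\nu\in C^1(U)$. We have $\nabla\nu=\Pi\,\nabla^2u/w$ and $\nabla_\nu\nu=\Pi\,\nabla w/w$, so the first integral on the right is $\mathcal B(Z)$.

In case (N), $\nu$ is tangent to $\partial M$ and the last bracket equals $\II(\nu,\nu)$. In case (D), we have $\nu=\pm n$ on $U\cap\partial M$, and the bracket equals $\mathrm{tr}\,\II-\langle\nabla W,n\rangle$. Both are nonnegative.
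\end{proof}

\section{A comparison result for eigenfunctions}\label{sec:arcsine}

Throughout this section $p$ is fixed, and we set
\[
\theta:=\frac1p,\qquad a:=1-\theta,\qquad\omega(t):=t^\theta(1-t)^{1-\theta},\qquad v(t):=t^{1-\theta}(1-t)^\theta.
\]
On $(0,1)$ these functions satisfy
\begin{equation}\label{vw}
\omega\,v=t\,(1-t),\qquad\omega\,v'=a-t.
\end{equation}
For a function $\Phi$ on $[0,1]$, we define
\[
\overline\Phi:=\frac{\sin\pi\theta}{\pi}\int_0^1\frac{\Phi}{\omega}\,dt,\qquad E(\Phi):=\frac{2\,\theta^2}{a}\int_0^1\big(\overline\Phi-\Phi\big)\,\frac v\omega\,dt.
\]
Thus $\overline\Phi$ is the average of $\Phi$ under the generalized arcsine law $\mathrm{Beta}(1-\theta,\theta)$. The weight $v/\omega$ is proportional to the density of $\mathrm{Beta}(2-2\theta,2\theta)$. Both laws have mean $a$, so $E$ vanishes on affine functions.

\begin{theorem}[Arcsine comparison]\label{thm:arcsine}
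Assume \eqref{ricci} and either {\rm(N)} or {\rm(D)}. Let $u$ be any eigenfunction, with eigenvalue $\lambda=(p-1)\,\kappa^p$, $\kappa>0$. Set
\[
P:=|\nabla u|^p+\kappa^p|u|^p,\qquad\tau:=\frac{|\nabla u|^p}{P},
\]
with $\tau=0$ where $P=0$. Then, for every continuous convex function $\Phi$ on $[0,1]$,
\begin{equation}\label{arcsine}
\int\Phi(\tau)\,P\,d\mu\le\left(\overline\Phi+\frac K{\kappa^2}\,E(\Phi)\right)\int P\,d\mu.
\end{equation}
\end{theorem}

We will add the divergence theorem for one multiple of $P\,\nu$ to Lemma \ref{lm:bochner} for another one. The two multipliers are chosen so that the terms linear in $H$ cancel.

\subsection{Two auxiliary functions}
For $y\in C^1(0,1)$ we set
\begin{equation}\label{L}
\mathcal Ly:=\frac{t(1-t)\,y'+(t-a)\,y}{a}=\frac\omega a\,(v\,y'-v'\,y).
\end{equation}

\begin{lemma}\label{lm:fg}
Let $\Phi\not\equiv0$ be smooth and convex on $[0,1]$, with $\Phi(0)=0$ and $\overline\Phi=0$. Define
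\[
f(t):=\theta\int_0^t\frac\Phi\omega\,ds,\qquad g(t):=\frac\theta a\int_0^t(v'f-v\,f')\,ds,
\]
so that
\begin{equation}\label{system}
p\,\omega\,f'=\Phi\qquad\mbox{and}\qquad p\,\omega\,g'=-\mathcal Lf.
\end{equation}
Then the following facts hold.
\begin{itemize}
\item[(i)] The function $\rho:=f/v$ is smooth on $[0,1]$, and $g\in C^1([0,1])$.
\item[(ii)] The function $g$ is strictly increasing, with $g(0)=0$ and $g(1)=E(\Phi)$.
\item[(iii)] We have $\mathcal Lg\ge0$.
\item[(iv)] For some $C>0$, we have $|f|\le C\,t^{2-\theta}$ and $C^{-1}t^{3-2\theta}\le g\le C\,t^{3-2\theta}$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\Phi$ is not affine, so Jensen's inequality gives $\Phi(a)<\overline\Phi=0$. By convexity, $\Phi'(0)<0$. Moreover $f(1)=0$, because $\overline\Phi=0$.

A change of variables gives
\[
\rho(t)=\theta\,(1-t)^{-\theta}\int_0^1\Phi(ts)\,s^{-\theta}(1-ts)^{\theta-1}\,ds.
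\]
Thus $\rho$ is smooth on $[0,1)$, with $\rho(0)=0$ and $\rho'(0)=\theta\,\Phi'(0)/(2-\theta)<0$. Writing $f=-\theta\int_t^1\Phi/\omega$, we see in the same way that $\rho$ is smooth at $t=1$. Since
\begin{equation}\label{gprime}
g'=-\frac\theta a\,v^2\rho',
\end{equation}
this proves (i).

For $t\ne a$, we consider
\[
Q(t):=\frac{\theta\,\Phi(t)}{a-t}=-\theta\,\frac{\Phi(t)-\Phi(a)}{t-a}+\frac{\theta\,\Phi(a)}{a-t},\qquad J:=f-v\,Q.
\]
As $\Phi$ is convex and $\Phi(a)<0$, we have $Q'<0$ on both sides of $a$. By \eqref{vw}, $f'=Q\,v'$. Therefore
\[
J'=-v\,Q'>0\qquad\mbox{and}\qquad g'=\frac\theta a\,v'J\qquad\mbox{on }(0,a)\cup(a,1).
\]
Since $J(0)=J(1)=0$, the function $J$ is positive on $(0,a)$ and negative on $(a,1)$. So is $v'$, and hence $g'>0$ on both intervals. An integration by parts gives
\[
g(1)=-\frac{2\theta}a\int_0^1v\,f'\,dt=E(\Phi),
\]
which proves (ii).

Assertion (iii) means that $v\,g'\ge v'g$. For $t\ge a$ this is clear, since $v'\le0$. For $t<a$, the monotonicity of $J$ gives
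\[
g(t)=\frac\theta a\int_0^tv'J\,ds\le\frac\theta a\,v(t)\,J(t),
\]
and we multiply by $v'(t)>0$.

Finally, (iv) follows from $\rho(0)=0$, $\rho'(0)<0$, \eqref{gprime} and (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:arcsine}}
We start with some reductions. Multiplying all lengths by $\kappa$, we may assume that $\kappa=1$; this replaces $K$ by $K/\kappa^2$. By approximation with Bernstein polynomials, which preserve convexity, we may assume that $\Phi$ is smooth. Taking $\varphi=u$ in \eqref{eq} gives
\begin{equation}\label{mean}
\int\tau\,P\,d\mu=a\int P\,d\mu,
\end{equation}
so \eqref{arcsine} is an equality for affine functions. After subtracting one of them, we may assume that $\Phi$ is as in Lemma \ref{lm:fg}. Below, $\Phi$, $f$, $g$, $\rho$ and $\omega$ are evaluated at $\tau$.

\smallskip
\noindent{\it Step 1: pointwise identities.} We work on $U\cap\{u\ne0\}$, which has full measure in $U$, and we set $\sigma=\mathrm{sign}\,u$. The equation reads
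\[
w^{p-1}H+(p-1)\,w^{p-2}\,\partial_\nu w=-(p-1)\,|u|^{p-2}u.
\]
Moreover, $\partial_\nu|u|^p=p\,\sigma\,|u|^{p-1}w=p\,\sigma P\,\omega$. It follows that
\begin{equation}\label{flow}
\partial_\nu P=-\frac\tau a\,P\,H,\qquad\partial_\nu\tau=-p\,\sigma\,\omega-\frac{\tau(1-\tau)}a\,H,\qquad\frac{\partial_\nu w}w=-\frac\theta a\,H-\sigma\,\frac\omega\tau.
\end{equation}
By the first two identities and \eqref{L}, every $y\in C^1(0,1)$ satisfies
\begin{equation}\label{divy}
\dv\big(P\,y(\tau)\,\nu\big)=-P\,\big[p\,\sigma\,\omega\,y'+H\,\mathcal Ly\big].
\end{equation}

Fix $\delta>0$. We choose a smooth nondecreasing cut-off $\chi=\chi(w)$, equal to $0$ for $w\le\delta$ and to $1$ for $w\ge2\delta$, such that $\eta:=w\,\chi'(w)\le4$. From \eqref{divy}, \eqref{system} and the last identity in \eqref{flow}, we get
\begin{align*}
\dv(\sigma\chi Pf\,\nu)&=-\chi P\,\big[\Phi+\sigma H\,\mathcal Lf\big]-\eta P\left[\frac\theta a\,\sigma f\,H+\frac{f\,\omega}\tau\right],\\
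H\,\dv(\chi Pg\,\nu)&=\chi P\,\big[\sigma H\,\mathcal Lf-H^2\,\mathcal Lg\big]-\eta P\left[\frac\theta a\,g\,H^2+\sigma\,\frac{g\,\omega}\tau\,H\right].
\end{align*}
Their sum is
\begin{equation}\label{sum}
\dv(\sigma\chi Pf\,\nu)+H\,\dv(\chi Pg\,\nu)=-\chi P\,\big[\Phi+H^2\,\mathcal Lg\big]-\eta\,P\,\mathcal R,
\end{equation}
where
\[
\mathcal R:=\frac\theta a\,g\,H^2+\sigma\left(\frac\theta a\,f+\frac{g\,\omega}\tau\right)H+\frac{f\,\omega}\tau.
\]
By Lemma \ref{lm:fg}(iv), the coefficient of $H^2$ is at least a positive multiple of $\tau^{3-2\theta}$. The coefficient of $H$ is $O(\tau^{2-\theta})$, and the last term is bounded. Completing the square, we obtain
\begin{equation}\label{remainder}
\mathcal R\ge-C,\qquad\mbox{with }C=C(p,\Phi).
\end{equation}

\smallskip
\noindent{\it Step 2: integration.} The function $\tau$ is $C^1$ on the whole of $U$. By Lemma \ref{lm:fg}(i), the field
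\[
\sigma\chi Pf\,\nu=\chi\,\rho(\tau)\,u\,w^{p-1}\,\nu
\]
is therefore $C^1$, with compact support in $U$. Its normal component vanishes on $\partial M$, in both cases (N) and (D). Hence its divergence has zero integral.

Lemma \ref{lm:bochner} applies to $Z=\chi\,P\,g(\tau)$. We integrate \eqref{sum}, and use $\mathcal Lg\ge0$ and \eqref{remainder}. This gives
\begin{equation}\label{key}
\int\chi\,\Phi(\tau)\,P\,d\mu+\mathcal B(Z)\le4\,C\int_{\{\delta\le w\le2\delta\}}P\,d\mu.
\end{equation}
For fixed $u$, the three factors of $Z$ are nonnegative and nondecreasing in $w$. By \eqref{ricci} and Lemma \ref{lm:fg}(ii), we thus have
\[
\mathcal B(Z)\ge-K\int Z\,d\mu\ge-K\,E(\Phi)\int P\,d\mu.
\]
We now let $\delta\searrow0$. The right-hand side of \eqref{key} tends to $0$. Since $\Phi(0)=0$, we have $\chi\,\Phi(\tau)\to\Phi(\tau)$ everywhere, including the critical set. Dominated convergence gives \eqref{arcsine}.\qed

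\subsection{The derivative of the Rayleigh quotient}
If $F\ge0$ is continuous and not identically zero, then
\begin{equation}\label{entropy}
\frac\partial{\partial r}\log\|F\|_r=\frac1{r^2}\left(\frac{\int F^r\log F^r\,d\mu}{\int F^r\,d\mu}-\log\int F^r\,d\mu\right).
\end{equation}
In particular, $\partial_r\log R_r(u)$ is jointly continuous in $r$ and in the nonconstant function $u\in C^1(M)$.

\begin{proposition}\label{prop:der}
Let $u$ be as in Theorem \ref{thm:arcsine}. There is a universal constant $C_0$ such that
\begin{equation}\label{der}
\frac\partial{\partial r}\bigg|_{r=p}\log\frac{R_r(u)}{\pi_r}\le\frac{C_0\,K}{2\,p^2}\left(\frac{\pi_p}{R_p(u)}\right)^2.
\end{equation}
\end{proposition}

\begin{proof}
We normalize $\|u\|_p=1$, so that $\int w^p\,d\mu=\lambda$. We test \eqref{eq} with $u\,\log(|u|+\varepsilon)$ and let $\varepsilon\searrow0$. Since $w=0$ almost everywhere on $\{u=0\}$, monotone convergence gives
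\[
\int w^p\,\big(\log|u|+1\big)\,d\mu=\lambda\int|u|^p\log|u|\,d\mu.
\]
We insert this in \eqref{entropy} and recall that $\lambda=(p-1)\kappa^p$. We find
\begin{equation}\label{derR}
\frac\partial{\partial r}\bigg|_{r=p}\log R_r(u)=\frac{I-p-\log(p-1)}{p^2},\qquad I:=\frac1\lambda\int w^p\log\frac{w^p}{\kappa^p|u|^p}\,d\mu.
\end{equation}
On the other hand, a direct computation gives
\begin{equation}\label{derpi}
\frac d{dp}\log\pi_p=\frac{I_0-p-\log(p-1)}{p^2},\qquad I_0:=\frac1a+\pi\cot\pi\theta=\Psi(2-\theta)-\Psi(\theta),
\end{equation}
where $\Psi=\Gamma'/\Gamma$. We have to compare $I$ with $I_0$.

Consider the function
\[
\Phi_0(t):=t\,\log\frac t{1-t},\qquad\Phi_0''(t)=\frac1{t\,(1-t)^2}>0.
\]
It is an increasing limit of continuous convex functions on $[0,1]$, and it is integrable against $1/\omega$ and $v/\omega$. Hence \eqref{arcsine} holds for $\Phi_0$. Its left-hand side is $\lambda\,I$, while $\int P\,d\mu=\lambda/a$ by \eqref{mean}. We now use the formula
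\[
\int_0^1t^{\alpha-1}(1-t)^{\beta-1}\log\frac t{1-t}\,dt=B(\alpha,\beta)\,\big(\Psi(\alpha)-\Psi(\beta)\big).
\]
It gives $\overline{\Phi_0}=a\,I_0$ and $E(\Phi_0)=2\,\theta^2\,b(\theta)/a$, where
\[
b(\theta):=B(3-2\theta,2\theta)\,\big[\Psi(2-\theta)-\Psi(\theta)-\Psi(3-2\theta)+\Psi(2\theta)\big].
\]
Since $R_p(u)/\pi_p=\kappa\,\sin(\pi\theta)/(2\pi\theta)$, we conclude that
\[
I-I_0\le\frac K{\kappa^2}\,\frac{2\,\theta^2}{a^2}\,b(\theta)=\frac K2\left(\frac{\pi_p}{R_p(u)}\right)^2\frac{b(\theta)\,\sin^2\pi\theta}{\pi^2\,(1-\theta)^2}.
\]
The function $b$ is continuous on $(0,1]$, and $b(\theta)=O(\theta^{-2})$ as $\theta\searrow0$. So the last fraction is bounded on $(0,1)$, and we call $C_0$ its supremum. Subtracting \eqref{derpi} from \eqref{derR} gives \eqref{der}.
\end{proof}

\section{Proof of Theorem \ref{main} and its corollaries}\label{sec:proof}

\subsection{Monotonicity of the variational eigenvalues}\label{sec:mono}
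We exclude the trivial case $k=1$ in (N), so that $\Lambda_k>0$. Set $\phi(p):=\Lambda_k(p)/\pi_p$. We fix $p$ and take
\[
\mathcal A:=T^m\big(S_p(\Lambda_k(p))\big),
\]
with $m$ as in Lemma \ref{lm:T}. By Lemmas \ref{lm:T} and \ref{lm:lsc}, this is a compact symmetric subset of $C^1(M)$ with genus at least $k$. It is therefore admissible in \eqref{minmax} {\it for every exponent}. Moreover, $\max_{\mathcal A}R_p=\Lambda_k(p)$.

Every maximizer of $R_p$ on $\mathcal A$ is an eigenfunction. Indeed, it has the form $u=T\tilde u$, with $R_p(\tilde u)\le\Lambda_k(p)=R_p(T\tilde u)$. The equality case of Lemma \ref{lm:T} then shows that $\tilde u$ is an eigenfunction and that $u=\tilde u$.

Now let $q_j\searrow p$, and let $u_j$ maximize $R_{q_j}$ on $\mathcal A$. Up to a subsequence, $u_j\to u$ in $C^1(M)$. Since $R_{q_j}\to R_p$ uniformly on $\mathcal A$, the limit $u$ maximizes $R_p$. Thus $u$ is an eigenfunction and $R_p(u)=\Lambda_k(p)$. We have
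\[
\Lambda_k(q_j)\le R_{q_j}(u_j)\qquad\mbox{and}\qquad\Lambda_k(p)\ge R_p(u_j).
\]
By the mean value theorem, there are $r_j\in(p,q_j)$ such that
\begin{equation}\label{danskin}
\frac{\log\phi(q_j)-\log\phi(p)}{q_j-p}\le\frac\partial{\partial r}\bigg|_{r=r_j}\log\frac{R_r(u_j)}{\pi_r}\ \longrightarrow\ \frac\partial{\partial r}\bigg|_{r=p}\log\frac{R_r(u)}{\pi_r}.
\end{equation}
By Proposition \ref{prop:der}, the limit is at most $C_0K/(2\,p^2\phi(p)^2)$. Since the sequence $q_j$ was arbitrary, the function $G(p):=\phi(p)^2+C_0K/p$ satisfies
\begin{equation}\label{dini}
\limsup_{q\searrow p}\frac{G(q)-G(p)}{q-p}\le0,\qquad\mbox{for every }1<p<\infty.
\end{equation}

Finally, let $q<p$ and $\varepsilon>0$. By Lemma \ref{lm:lsc}, the set
\[
\{r\in[q,p]\,:\,G(r)\le G(q)+\varepsilon\,(r-q)\}
\]
is closed. It contains $q$, and by \eqref{dini} its maximum cannot be smaller than $p$. Letting $\varepsilon\searrow0$, we get $G(p)\le G(q)$. This proves Theorem \ref{main}.

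\subsection{The limits $p\searrow1$ and $p\nearrow\infty$}\label{sec:limits}
Recall that $\pi_p$ tends to $2$ at both ends. By Theorem \ref{main}, Corollary \ref{cor:ends} follows from
\begin{equation}\label{limits}
\limsup_{p\searrow1}\Lambda_k(p)\le h_k\qquad\mbox{and}\qquad\liminf_{p\nearrow\infty}\Lambda_k(p)\ge\frac2{D_k}.
\end{equation}

For the first inequality, let $h>h_k$ and $0<\varepsilon<1$. There are disjoint sets $A_1,\dots,A_k$ of positive measure and Lipschitz functions $f_1,\dots,f_k$, vanishing on $\partial M$ in case (D), such that
\[
\|\nabla f_i\|_1\le h\,\mu(A_i),\qquad\|f_i-1_{A_i}\|_1\le\varepsilon\,\mu(A_i).
\]
For $u=\sum c_if_i$, we then have
\[
\|\nabla u\|_1\le h\sum|c_i|\,\mu(A_i),\qquad\|u\|_1\ge(1-\varepsilon)\sum|c_i|\,\mu(A_i).
\]
So the $f_i$ span a space of dimension $k$, whose unit sphere has genus $k$. On this sphere $R_p\to R_1$ uniformly as $p\searrow1$, and $R_1\le h/(1-\varepsilon)$. The first inequality follows.

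For the second one, let $D>D_k$. Let $B_1,\dots,B_{k-1}$ be nonempty closed sets of diameter at most $D$, as in the definition of $D_k$. For $p>N$, the functionals
\[
u\longmapsto\max_{B_i}u+\min_{B_i}u,\qquad i=1,\dots,k-1,
\]
are odd and continuous on $X_p$. By (G3), they all vanish at some $u_p\in X_p$ with $\|u_p\|_p=1$ and $\|\nabla u_p\|_p\le\Lambda_k(p)+1/p$.

Suppose that $\Lambda_k(p_j)\to L<\infty$ along a sequence $p_j\nearrow\infty$. By Morrey's inequality, a subsequence of $u_{p_j}$ converges uniformly to an $L$-Lipschitz function $u$ with $\|u\|_\infty=1$. The functionals above vanish at $u$, so $|u|\le L\,D/2$ on each $B_i$. In case (D), the same bound holds within distance $D/2$ of $\partial M$, where $u$ vanishes. Hence $1\le L\,D/2$, and \eqref{limits} is proved.

\subsection{Convex sets}
Let $\Omega\subset\mathbb R^N$ be bounded, open and convex, with $0\in\Omega$. We choose smooth convex sets $\Omega_\varepsilon$ such that
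\[
\Omega\subset\Omega_\varepsilon\subset(1+\varepsilon)\,\Omega.
\]
We claim that $\Lambda_k(p;\Omega_\varepsilon)\to\Lambda_k(p;\Omega)$ as $\varepsilon\searrow0$. For Dirichlet conditions, this follows from monotonicity under inclusion and from scaling.

For Neumann conditions, let $A\subset B$ be two consecutive sets in the chain above. All these sets satisfy a uniform cone condition. By the Sobolev and H\"older inequalities,
\[
\|u\|_{L^p(B\setminus A)}\le C\,|B\setminus A|^\alpha\,\|u\|_{W^{1,p}(B)},
\]
with $C$ and $\alpha>0$ independent of $\varepsilon$. Restricting functions from $B$ to $A$ thus gives $\Lambda_k(p;A)\le(1+o(1))\,\Lambda_k(p;B)$, provided that $\Lambda_k(p;B)$ stays bounded. We apply this first with $B=(1+\varepsilon)\Omega$, and then with $B=\Omega_\varepsilon$. The claim follows.

Therefore \eqref{mono} passes from $\Omega_\varepsilon$ to $\Omega$. The proof of \eqref{limits} applies unchanged on $\Omega$, and Corollary \ref{cor:convex} follows.

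\appendix

\section{Optimality and strict monotonicity}\label{app}

For $K=0$ and $q<p$, our results form the chain
\begin{equation}\label{chain}
\frac1{D_k}\le\frac{\Lambda_k(p)}{\pi_p}\le\frac{\Lambda_k(q)}{\pi_q}\le\frac{h_k}2.
\end{equation}
The next result shows that all three inequalities are sharp at the same time.

\begin{proposition}
Fix $N\ge1$, one of the two boundary conditions, and $k$ as in Corollary \ref{cor:ends}. There are boxes in $\mathbb R^N$ for which the ratio of the two ends of \eqref{chain} is arbitrarily close to $1$.
\end{proposition}

\begin{proof}
For Neumann conditions, take $(0,1)\times(0,\varepsilon)^{N-1}$. Cutting at $x_1=(j-1/2)/(k-1)$, for $j=1,\dots,k-1$, gives $h_k\le2\,(k-1)$. Cutting into $k-1$ equal boxes gives $D_k^2\le(k-1)^{-2}+(N-1)\,\varepsilon^2$. We let $\varepsilon\searrow0$.

For Dirichlet conditions and $N\ge2$, take $(0,1)\times(0,L)^{N-1}$. Then $D_k\le1$. Cutting a long side into $k$ equal parts gives $h_k\le2+2\,(k+N-2)/L$. We let $L\nearrow\infty$. For $N=1$, the interval $(0,1)$ has $h_k\le2\,k$ and $D_k\le1/k$.
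\end{proof}

\begin{proposition}
Assume {\rm(N)} with $k\ge2$, or {\rm(D)}. Suppose that $\Ric_\mu>0$, or that $M$ is a smooth Euclidean domain with constant weight and {\rm(D)} holds. Then $\Lambda_k(p)/\pi_p$ is strictly decreasing in $p$.
\end{proposition}

\begin{proof}
We may take $K=0$. If the claim fails, then $\phi$ is constant on some interval $[p,p+\varepsilon]$. By \eqref{danskin}, some eigenfunction $u$ gives equality in \eqref{der}, and thus in \eqref{arcsine} for $\Phi_0$. Since $\Phi_0(t)-t^2$ is convex, $u$ also gives equality for $\Phi(t)=t^2$.

We normalize this function as in Lemma \ref{lm:fg}. Then \eqref{key} shows that $\mathcal B(Z)\to0$ as $\delta\searrow0$. The three terms of $\mathcal B(Z)$ are nonnegative, and on $U$ we have $g(\tau)>0$ and $\partial Z/\partial w\ge\chi\,p\,w^{p-1}g(\tau)$. By Fatou's lemma,
\[
\nabla\nu=0\qquad\mbox{and}\qquad\Ric_\mu(\nu,\nu)=0\qquad\mbox{on }U.
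\]
This is impossible if $\Ric_\mu>0$.

In the Euclidean case, choose $x_0\in U$ with $u(x_0)\ne0$, and let $\Sigma$ be the hyperplane through $x_0$ orthogonal to $\nu(x_0)$. Since $\nu$ is locally constant, near each point of $U$ the function $u$ depends only on the coordinate along $\nu$. Hence
\[
\{x\in\Sigma\cap M\,:\,u(x)=u(x_0),\ \nabla u(x)=\nabla u(x_0)\}
\]
is open and closed in $\Sigma$, because it does not meet $\partial M$. So $\Sigma\subset M$. For $N\ge2$ this contradicts the boundedness of $M$.
\end{proof}

In the Euclidean alternative of the last proposition we assume $N\ge2$. For $N=1$ the domain is an interval, where \eqref{chain} consists of equalities.

\begin{thebibliography}{99}

\bibitem{Bo} V. Bobkov, Non-Ljusternik--Schnirelman eigenvalues of the pure $p$-Laplacian exist, arXiv:2604.01138.

\bibitem{Br} L. Brasco, On principal frequencies and isoperimetric ratios in convex sets, Ann. Fac. Sci. Toulouse Math. {\bf 29} (2020).

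\bibitem{BPS} L. Brasco, E. Parini, M. Squassina, Stability of variational eigenvalues for the fractional $p$-Laplacian, Discrete Contin. Dyn. Syst. {\bf 36} (2016).

\bibitem{BBP} L. Briani, G. Buttazzo, F. Prinari, On a class of Cheeger inequalities, Ann. Mat. Pura Appl. {\bf 202} (2023).

\bibitem{Bu} P. Buser, A note on the isoperimetric constant, Ann. Sci. \'Ecole Norm. Sup. {\bf 15} (1982).

\bibitem{CDP} T. Champion, L. De Pascale, Asymptotic behaviour of nonlinear eigenvalue problems involving $p$-Laplacian-type operators, Proc. Roy. Soc. Edinburgh Sect. A {\bf 137} (2007).

\bibitem{DM} M. Degiovanni, M. Marzocchi, Limit of minimax values under $\Gamma$-convergence, Electron. J. Differential Equations (2014).

\bibitem{DPM} N. De Ponti, A. Mondino, Sharp Cheeger--Buser type inequalities in $\mathrm{RCD}(K,\infty)$ spaces, J. Geom. Anal. {\bf 31} (2021).

\bibitem{FNT} V. Ferone, C. Nitsch, C. Trombetti, A remark on optimal weighted Poincar\'e inequalities for convex domains, Rend. Lincei Mat. Appl. {\bf 23} (2012).

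\bibitem{Fu} K. Funano, Eigenvalues of Laplacian and multi-way isoperimetric constants on weighted Riemannian manifolds, arXiv:1307.3919.

\bibitem{Gr} M. Gromov, {\it Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.

\bibitem{He} J. Hersch, Sur la fr\'equence fondamentale d'une membrane vibrante: \'evaluations par d\'efaut et principe de maximum, Z. Angew. Math. Phys. {\bf 11} (1960).

\bibitem{HL} R. Hynd, E. Lindgren, Inverse iteration for $p$-ground states, Proc. Amer. Math. Soc. {\bf 144} (2016).

\bibitem{LU} O. A. Ladyzhenskaya, N. N. Ural'tseva, {\it Linear and quasilinear elliptic equations}, Academic Press, 1968.

\bibitem{Le} M. Ledoux, Spectral gap, logarithmic Sobolev constant, and geometric bounds, Surv. Differ. Geom. {\bf 9} (2004).

\bibitem{Lie} G. M. Lieberman, Boundary regularity for solutions of degenerate elliptic equations, Nonlinear Anal. {\bf 12} (1988).

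\bibitem{Lin} P. Lindqvist, On non-linear Rayleigh quotients, Potential Anal. {\bf 2} (1993).

\bibitem{Liu} S. Liu, An optimal dimension-free upper bound for eigenvalue ratios, arXiv:1405.2213.

\bibitem{Mi} E. Milman, On the role of convexity in isoperimetry, spectral gap and concentration, Invent. Math. {\bf 177} (2009).

\bibitem{Pa} E. Parini, Reverse Cheeger inequality for planar convex sets, J. Convex Anal. {\bf 24} (2017).

\bibitem{PP} L. E. Payne, G. A. Philippin, Some maximum principles for nonlinear elliptic equations in divergence form with applications to capillary surfaces and to surfaces of constant mean curvature, Nonlinear Anal. {\bf 3} (1979).

\bibitem{PW} L. E. Payne, H. F. Weinberger, An optimal Poincar\'e inequality for convex domains, Arch. Rational Mech. Anal. {\bf 5} (1960).

\bibitem{St} M. Struwe, {\it Variational methods}, fourth edition, Springer, 2008.

\bibitem{To} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, J. Differential Equations {\bf 51} (1984).

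\bibitem{Va} D. Valtorta, Sharp estimate on the first eigenvalue of the $p$-Laplacian, Nonlinear Anal. {\bf 75} (2012).

\bibitem{ZY} J. Q. Zhong, H. C. Yang, On the estimate of the first eigenvalue of a compact Riemannian manifold, Sci. Sinica Ser. A {\bf 27} (1984).

\end{thebibliography}

\end{document}
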